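\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bC}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\F}{\mathbf F}
\newcommand{\tY}{{\widetilde Y}}
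\newcommand{\tT}{{\widetilde T}}

\title{Subvarieties of geometric genus zero in complete intersections of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\bP^n$ be a very general complete intersection of multidegree $(d_1,\dots,d_c)$, and let $d=d_1+\dots+d_c$. Bastianelli and Pacienza proved that a $k$-dimensional subvariety of $X$ of geometric genus zero lies in the union of the lines of $X$, if $d\geq (3n-c-k+2)/2$ and the $d_i$ satisfy a quadratic inequality. We prove that if $n$ is large and $d\geq n+n^{6/7}\log n$, then every positive-dimensional subvariety of $X$ is either covered by rational normal curves or has generically finite canonical map. There is no condition on $c$ or on the individual degrees. For every $n$, we remove the quadratic inequality from their theorem, and we show that subvarieties of geometric genus zero are covered by lines or conics when $d\geq(4n-c-k+9)/3$. The proofs lift the subvariety to a Grassmannian, following Voisin and Clemens--Ran, and produce canonical forms from the Schur components of a conormal determinant.
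\end{abstract}

\maketitle

\section{Introduction}

A variety of general type is expected to contain few subvarieties without canonical forms, and one would like to list them. We consider this problem for a very general complete intersection $X\subset\bP^n$ of multidegree $(d_1,\dots,d_c)$, where
$$2\leq d_1\leq\dots\leq d_c\quad\text{and}\quad d:=d_1+\dots+d_c\geq n+2 .$$
Throughout, $Y\subset X$ is an integral subvariety of dimension $k\geq1$, $\tY$ is a desingularization, and $H$ is the hyperplane class. The geometric genus and the canonical map of $Y$ are those of $\tY$.

Ein \cite{E88} proved that $p_g(Y)>0$ when $d\geq 2n-c-k+1$. For hypersurfaces, Voisin \cite{V96,V98}, Pacienza \cite{P03,P04}, Clemens \cite{C03} and Clemens--Ran \cite{CR04} showed that lines account for the exceptions down to about $d=(3n-k)/2$. Riedl and Yang \cite{RY20} determined the rational curves in that range, and Abe \cite{Abe23} went beyond it, to degrees where conics appear. In arbitrary codimension, the main theorem of Bastianelli and Pacienza \cite[Theorem E]{BP26} is the following. Let $a\in\{0,1\}$, and assume that
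\begin{gather}
d\geq n+1+a+\frac{n-c-k}{2},\label{eq:linear}\\
\sum_{i=1}^c\frac{d_i(d_i+1)}2-a(d_1+d_c)\geq 3n-k-1.\label{eq:quadratic}
\end{gather}
If $h^0(K_\tY-aH)=0$, then $Y$ lies in the union of the lines of $X$. Since then, Seo \cite{S26}, building on Lou--Zhao \cite{LZ26}, has determined exactly when $X$ is algebraically hyperbolic. His result concerns the range $d\geq 2n-c-1$.

Our main result describes the subvarieties of geometric genus zero, and those not of general type, for $d\geq n+o(n)$ and uniformly in the multidegree.

\begin{theoremalpha}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, and let $X\subset\bP^n$ be a very general complete intersection of multidegree $(d_1,\dots,d_c)$ with
$$d\geq n+n^{6/7}\log n .$$
Then every subvariety $Y\subset X$ of dimension $k\geq1$ satisfies exactly one of the following:
\begin{itemize}
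\item[(i)] the canonical system of $\tY$ defines a map which is generically finite onto its image;
\item[(ii)] $Y$ is covered by rational normal curves of degree at most $\dfrac{n-c-k-2}{d-n-1}$.
\end{itemize}
\end{theoremalpha}

In this range, therefore, $Y$ has geometric genus zero if and only if it is not of general type, if and only if it is uniruled. The bound \eqref{eq:linear} becomes the first in a sequence of bounds.

\begin{corollaryalpha}\label{cor:hierarchy}
Let $X$ be as in Theorem \ref{thm:main}, and let $e\geq1$. If
$$d\geq n+1+\frac{n-c-k-1}{e+1},$$
then every $k$-dimensional subvariety which has geometric genus zero, or is not of general type, is covered by rational normal curves of degree at most $e$.
\end{corollaryalpha}

We have not computed $n_0$. For lines and conics, however, the method gives explicit statements valid for every $n$.

\begin{theoremalpha}\label{thm:conics}
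Let $X\subset\bP^n$ be a very general complete intersection, and let $Y\subset X$ be a subvariety of dimension $k\geq 1$ which is covered neither by lines nor by conics. If $3d\geq 4n-c-k+9$, then $p_g(Y)>0$. If $3d\geq 4n-c-k+14$, then the canonical map of $Y$ is generically finite.
\end{theoremalpha}

\begin{theoremalpha}\label{thm:lines}
Let $a\in\{0,1\}$, and let $X\subset\bP^n$ be a very general complete intersection satisfying \eqref{eq:linear}. Every $k$-dimensional subvariety $Y\subset X$ with $h^0(K_\tY-aH)=0$ lies in the union of the lines of $X$. If $a=0$, then $Y$ is itself covered by lines.
\end{theoremalpha}

So \eqref{eq:quadratic} is never needed. The first part of the next corollary was proved in \cite[Theorem A]{BP26} for $n\geq\max\{2c+k+a,\,c+k+3+2a\}$. The second gives the optimal form of \eqref{eq:linear} for $a=0$.

\begin{corollaryalpha}\label{cor:sharp}
Let $X\subset\bP^n$ be a very general complete intersection, and let $1\leq k\leq n-c$.
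\begin{itemize}
\item[(i)] If $a\in\{0,1\}$, $n\geq c+k+2+2a$ and $d\geq 2n-c-k$, then $h^0(K_\tY-aH)>0$ for every $k$-dimensional $Y\subset X$.
\item[(ii)] Let $d\geq n+8$. All $k$-dimensional subvarieties of geometric genus zero lie in the union of the lines of $X$ if and only if $2d\geq 3n-c-k+1$.
\end{itemize}
\end{corollaryalpha}

These results do not cover all complete intersections of general type, and we leave the following open.

\smallskip\noindent
\textbf{Question.} Is every subvariety of geometric genus zero covered by rational normal curves as soon as $d\geq n+2$?

\smallskip
The proofs start from the multiplication maps of \cite{C03,CR04,BP26}. In those papers, two consecutive maps of rank one single out a line through the general point $x\in Y$. In the same way, consecutive maps of rank $s$ single out an $s$-plane, and hence a map from $\tY$ to the Grassmannian $\bG(s,n)$. (Planes are attached to curves on threefolds in \cite{LZ26,S26}.) The bracket computation of Voisin and Clemens--Ran shows that a large part $W$ of the conormal space of the lifted family lies in $\bigoplus\Sym^{d_i}E$, where $E$ is the tautological bundle.

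For $s=1$ one classifies at this point how the line meets $X$. We replace this classification by two arguments. The first contracts $W$ with general linear forms. Each contraction either gains a hyperplane class or brings $W$ closer to a space that depends only on the $s$-plane. The second shows that $\det W^\vee$ exceeds a large multiple of the Pl\"ucker class. Geometric invariant theory gives such statements only for a power of the line bundle \cite{KN79,N84}, which is not enough for $p_g$. We treat the first power by a concentration estimate in the spirit of Keyl and Werner \cite{KW01}; see also \cite{FW20}. In the one remaining case the map to the Grassmannian has positive-dimensional fibres, and Castelnuovo's bound shows that they are rational normal curves.

Section \ref{s:prelim} fixes the setting. The $s$-planes are constructed in Section \ref{s:mult} and the conormal sheaves in Section \ref{s:int}. Section \ref{s:pos} contains the two positivity arguments. Theorem \ref{thm:main} is proved in Section \ref{s:main}, and the explicit results in Section \ref{s:explicit}.

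\section{Setting and preliminaries}\label{s:prelim}

\subsection{Notation}
The ground field is $\bC$, and $\bP^n$ is the space of lines in a vector space $V$. We put
$$S^j=\Sym^jV^*,\qquad S^\dd=\bigoplus_iS^{d_i},\qquad S^{\dd-1}=\bigoplus_iS^{d_i-1},\qquad \kappa=d-n-1,\qquad r=n-c-k.$$
A subscript $x$ denotes the subspace of forms vanishing at $x\in\bP^n$. An element $l\otimes v$ of $\mathfrak{gl}(V)=S^1\otimes V$ acts on forms as the derivation $l\partial_v$.

For divisor classes on $\tY$ we write $A\geq B$ if $A-B$ has a nonzero section. A subspace of the generic fibre of a vector bundle is identified with the saturated subsheaf it defines, and the same letter denotes its fibre at a general point. Such a subsheaf $W$ is a subbundle outside codimension two. We ignore subsets of codimension two, and set $\delta(W)=-c_1(W)$.

\begin{lemma}[cf. {\cite[Lemma 3.1]{CR04}}]\label{lem:gg}
Let $\mathcal M$ be the kernel of a surjection from a trivial bundle onto a bundle with determinant $A$. If there is a generically surjective map $\mathcal M^{\oplus b}\to\mathcal N$, then $c_1(\mathcal N)\geq-bA$.
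\end{lemma}
\begin{proof}
The bundles $\bigwedge^j\mathcal M\otimes A=\bigwedge^{\rk\mathcal M-j}\mathcal M^\vee$ are globally generated. Hence so is every exterior power of $\mathcal M^{\oplus b}$ twisted by $bA$.
\end{proof}

\subsection{Vertical tangent spaces}
We use the invariant families of \cite[\S1]{CR04} and \cite[\S2]{BP26}. Spread $Y$ out over a slice transversal to the $\mathrm{GL}(V)$-orbits in $S^\dd$, and translate by the group. This gives an \'etale map $U\to S^\dd$, a smooth projective family $\cY\to U$ and a morphism $\pi\colon\cY\to\bP^n$, all equivariant. The fibre over $\F=(F_1,\dots,F_c)$ is mapped birationally onto a subvariety of $V(\F)$. Since $X$ is very general, $\tY$ may be taken to be a very general fibre. We are free to shrink $U$ and to blow up $\cY$.

Let $g$ be an equivariant morphism from $\cY$ to a projective homogeneous space $B$. At a general point $y\in\cY$ lying over $\F$, let $T_g\subset S^\dd$ be the image of $\ker dg$.

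\begin{lemma}\label{lem:adj}
\begin{itemize}
\item[(i)] We have $T_g+\mathfrak{gl}(V)\cdot\F=S^\dd$. Moreover $T_g\supset\mathfrak p\cdot\F$, where $\mathfrak p$ is the Lie algebra of the stabilizer of $g(y)$.
\item[(ii)] If $g|_\tY$ is generically finite onto its image, then $K_\tY\geq g^*K_B+c_1(S^\dd\otimes\cO/T_g)$.
\end{itemize}
\end{lemma}
\begin{proof}
The vector fields of $\mathfrak{gl}(V)$ on $\cY$ project onto $\mathfrak{gl}(V)\cdot\F$ and onto the tangent space of $B$. This gives (i). The normal sheaf of $g|_\tY$ has first Chern class $K_\tY-g^*K_B$. The differential of $g$ maps $T_\cY|_\tY/T_\tY=S^\dd\otimes\cO$ generically onto this sheaf, with generic kernel $T_g$. This gives (ii).
\end{proof}

Let $x=\pi(y)$ and $T=T_\pi$. Near $y$, the fibre $\pi^{-1}(x)$ is a submanifold of $S^\dd_x$ of codimension $r$, with tangent space $T$.

\subsection{Rational normal curves}

\begin{lemma}\label{lem:rnc}
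\begin{itemize}
\item[(i)] The rational normal curves of degree $e$ in $X$ sweep out a set of dimension at most $n-c-2-e\kappa$.
\item[(ii)] Let $\Gamma\subset\bP^u$ be integral, nondegenerate and of positive dimension. If $\Gamma$ is not a rational normal curve, then $u\geq2$ and its Hilbert function satisfies $h_\Gamma(j)\geq j(u+1)$ for all $j\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) These curves depend on $(e+1)(n+1)-4$ parameters in $\bP^n$, and each imposes $ed+c$ conditions on $S^\dd$.

(ii) Cutting by general hypersurfaces of large degree, we may assume that $\Gamma$ is a curve of degree at least $u+1$. Then $h_\Gamma(1)=u+1$. For $j\geq2$, Castelnuovo's bound for a general hyperplane section gives $h_\Gamma(j)-h_\Gamma(j-1)\geq\min\{\deg\Gamma,\,j(u-1)+1\}\geq u+1$.
\end{proof}

\section{Multiplication maps}\label{s:mult}

Put $M=S^1_x$ and $N=S^\dd_x/T$. For general $P_1,P_2,\ldots\in S^{\dd-1}$, let
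$$N_j=N/(MP_1+\dots+MP_j),\qquad\rho_j=\dim N_{j-1}-\dim N_j .$$
The sequence $(\rho_j)$ is non-increasing and has sum $r$. Let $t$ be the number of its nonzero terms. Lemmas \ref{lem:gg} and \ref{lem:adj} give
\begin{equation}\label{eq:first}
K_\tY\geq\kappa H+c_1(N)\geq(\kappa-t)H .
\end{equation}
For $s=1$, the next lemma is essentially \cite[Lemma 3.2]{CR04} and \cite[Lemma 4.2]{BP26}.

\begin{lemma}\label{lem:run}
Suppose that
\begin{equation}\label{eq:run}
\rho_{q+1}=\dots=\rho_\theta=s\geq1,\qquad q\geq 0,\quad\theta\geq q+2 .
\end{equation}
There is a subspace $Z\subset M$ of codimension $s$, depending only on $T$ and $q$, such that the following hold for $I=Z\cdot S^{\dd-1}$ and $N'=S^\dd_x/(T+I)$.
\begin{itemize}
\item[(i)] The map $(M/Z)^{\oplus\theta}\to N'$ given by $P_1,\dots,P_\theta$ is injective, with cokernel $N_\theta$.
\item[(ii)] The image of $I$ in $N$ is $ZP_1+\dots+ZP_q$.
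\end{itemize}
\end{lemma}
\begin{proof}
Let $P,P'\in S^{\dd-1}$ be general, and let $Z$ be the kernel of $P\colon M\to N_q$. This map has maximal rank in a linear space of maps, so $ZP'\subset MP$ in $N_q$. Since $\rho_{q+2}=\rho_{q+1}$, we have $MP\cap MP'=0$ in $N_q$. Hence $ZP'=0$, and
$$Z=\{m\in M: mS^{\dd-1}=0\text{ in }N_q\}.$$
Thus $Z=Z(P_1,\dots,P_q)$ does not depend on $P$. It is contained in the kernel of $P\colon M\to N_{q+1}$, and equals it because both have codimension $s$. That kernel is symmetric in $P_1,\dots,P_{q+1}$. So $Z(P_1,\dots,P_q)=Z(P_2,\dots,P_{q+1})$, and $Z$ is independent of the $P_j$.

For $j\geq q$, the quotient of $N'$ by $MP_1+\dots+MP_j$ is $N_j$. So the rank sequence of $N'$ has $\theta$-th term $s$. It is non-increasing and bounded by $\dim M/Z=s$, which proves (i). An element of $I$ can be written in $N$ as $\sum_{j\leq q}m_jP_j$, and (i) forces $m_j\in Z$. This proves (ii).
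\end{proof}

\section{Integrability and the lift to the Grassmannian}\label{s:int}

In this section and the next we assume \eqref{eq:run}, and put $r'=\dim N'=\theta s+\dim N_\theta$. The linear forms in $Z$ cut out an $s$-plane $\Lambda\ni x$. After blowing up we obtain an equivariant morphism
$$\gamma\colon\cY\longrightarrow\bG=\bG(s,n).$$
Let $E\subset V\otimes\cO$ be the pull-back to $\tY$ of the tautological bundle of rank $s+1$. Thus $E^\vee=S^1/Z$, and we set $L=c_1(E^\vee)$. The canonical classes of $\bG$ and of the flag variety $\{(x,\Lambda):x\in\Lambda\}$ pull back to $-(n+1)L$ and $-(s+1)H-nL$. We say that $\gamma$ is generically finite if $\gamma|_\tY$ is generically finite onto its image.

Let $\tT=T_{(\pi,\gamma)}$ and $T_0=T_\gamma$. Then $\tT$ has codimension at most $s$ in $T_0$. Differentiating $Z$ along $\pi^{-1}(x)$ gives a map
$$\phi\colon T\longrightarrow\Hom(Z,M/Z),\qquad G\longmapsto\phi_G,$$
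with kernel $\tT$. By equivariance, for $m\in M$ and $v\in V$ we have
\begin{equation}\label{eq:jac}
m\,\partial_v\F\in T,\qquad\phi_{m\partial_v\F}(z)=z(v)\,m .
\end{equation}
In particular $\phi$ is surjective. Let $\Phi=\phi(T\cap I)$ and $\epsilon=\dim\Phi$. The integrability statements \cite[Lemma 6.1]{CR04} and \cite[Proposition 5.1]{BP26} say that $\epsilon=0$ in their range. An upper bound is enough for us.

\begin{lemma}\label{lem:eps}
We have $\theta\lceil\epsilon/s\rceil\leq r-r'+\epsilon$.
\end{lemma}
\begin{proof}
Each $\varphi\in\Hom(Z,M/Z)$ induces a map $I\to S^\dd_x/I$, $zP\mapsto\varphi(z)P$. Let $G,G'$ be local vector fields on $\pi^{-1}(x)$ with values in $T\cap I$. Their bracket lies in $T$, and by the Leibniz rule it equals $\phi_G(G')-\phi_{G'}(G)$ modulo $I$. Hence $\phi_G(G')=\phi_{G'}(G)$ in $N'$. It follows that the natural map $I\to\Hom(\Phi,N')$ vanishes on $I\cap\tT$. Its rank is therefore at most $\dim I/(I\cap\tT)=r-r'+\epsilon$.

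A condition $\varphi(z)=0$ has codimension at most $s$ in $\Phi$. So we can successively choose $\varphi_j\in\Phi$ and $z_j\in Z$, for $1\leq j\leq\lceil\epsilon/s\rceil$, with $\varphi_j(z_j)\neq0$ and $\varphi_{j'}(z_j)=0$ for $j'>j$. The map
$$(Q_j)_j\longmapsto\Big(\varphi_{j'}\big(\textstyle\sum_jz_jQ_j\big)\Big)_{j'},\qquad Q_j\in S^{\dd-1},$$
is block triangular. By Lemma \ref{lem:run}(i), each diagonal block $Q\mapsto\varphi_j(z_j)Q\in N'$ has rank at least $\theta$.
\end{proof}

Write $E_j=(\Sym^jE^\vee)^\vee\cong\Sym^jE$, and $E_\ee=\bigoplus_iE_{e_i}$ for $\ee=(e_1,\dots,e_c)$. Forms act on these bundles by contraction, the transpose of multiplication. We choose a vector representing $x$, and denote by $x^{e_i}$ the evaluation at $x$, placed in the $i$-th summand. For $W\subset E_\ee$ and a subspace $A\subset E^\vee$ at a general point, put
$$W[A]=\{w\in W:A\cdot w=0\}.$$
Then $\dim W/W[A]$ is the dimension of the image of $A\cdot S^{\ee-1}$ in $W^*$. Our conormal sheaves are
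$$W_0=(T_0+I)^\perp\ \subset\ W=(\tT+I)^\perp\ \subset\ (S^\dd/I)^*=E_\dd .$$

\begin{proposition}\label{prop:W}
\begin{itemize}
\item[(i)] $W$ contains every $x^{d_i}$, it has rank $c+s(n-s)+r'-\epsilon$, and $\rk W/W_0\leq s$.
\item[(ii)] For every $A\subset M/Z$ we have $\dim W/W[A]\geq(n-s+\theta-\epsilon)\dim A$.
\item[(iii)] $W_0$ is constant along each component of a general fibre of $\gamma|_\tY$. For every $A\subset E^\vee$ we have $\dim W_0[A]\leq(s+1-\dim A)(n-s)$.
\item[(iv)] We have
\begin{equation}\label{eq:KW}
K_\tY\geq\delta(W)-(s+1)H-(n+q+\epsilon)L .
\end{equation}
If $\gamma$ is generically finite, then also
\begin{equation}\label{eq:KW0}
K_\tY\geq\delta(W_0)-(n+1+q+\epsilon)L .
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
Part (i) follows from the exact sequence
$$0\longrightarrow\Hom(Z,M/Z)/\Phi\longrightarrow S^\dd_x/(\tT+I)\longrightarrow N'\longrightarrow0 .$$
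By \eqref{eq:jac}, the image of $A\cdot S^{\dd-1}$ in the middle term contains the image of $\Hom(Z,A)$, of dimension at least $(n-s)\dim A-\epsilon$. Its image in $N'$ has dimension at least $\theta\dim A$ by Lemma \ref{lem:run}(i). This proves (ii).

The space $T_0$ is the intersection of $0\oplus S^\dd$ with the tangent space to the image of $\cY\to\bG\times S^\dd$. So it is locally constant along the general fibres of this map. By Lemma \ref{lem:adj}(i), an element $w\in W_0[A]$ is determined by the bilinear form $(l,v)\mapsto\langle w,l\partial_v\F\rangle$ on $S^1\times V$, and this form vanishes for $v\in E$. It also vanishes when $l|_E\in A$. This proves (iii).

By Lemma \ref{lem:run}(ii), the image of $I$ in $S^\dd/\tT$ is spanned by $q+\epsilon$ spaces of the form $ZP$. The same holds for its image in $S^\dd/T_0$. By Lemma \ref{lem:gg}, both images have $c_1\geq-(q+\epsilon)L$. Modulo torsion, the two quotients are $W^\vee$ and $W_0^\vee$. Now (iv) follows from Lemma \ref{lem:adj}(ii).
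\end{proof}

\section{Positivity of the conormal sheaves}\label{s:pos}

Since $E^\vee$ is globally generated, every subsheaf $W\subset E_\ee$ satisfies $\delta(W)\geq0$. In this section we obtain better lower bounds.

\subsection{Contractions}
Consider any pair $W_0\subset W\subset E_\ee$ such that $W$ contains every $x^{e_i}$. Fix $i$ with $e_i\geq1$, and choose a general $h\in S^1$. The \emph{contraction at $i$} is the map which contracts the $i$-th summand with $h$ and is the identity on the others. It lowers $e_i$ by one. Let $W_0'\subset W'$ be the saturations of the images, and let $K\subset W$ be the kernel. The new pair is of the same kind, and $\rk W'/W_0'\leq\rk W/W_0$. If $W_0$ is constant along the fibres of $\gamma$, so is $W_0'$.

\begin{lemma}\label{lem:contract}
We have $\delta(W)\geq\delta(K)+\delta(W')$, and similarly for $W_0$. If $x^{e_i}\notin W_0$ and $\rk W'/W_0'=\rk W/W_0$, then
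$$\delta(W)\geq\delta(K)+\delta(W')+H .$$
\end{lemma}
\begin{proof}
The class $\delta(W)-\delta(K)-\delta(W')$ is that of the degeneracy divisor of $W/K\to W'$. Under the last assumptions we have $K\subset W_0$. The locus where $x^{e_i}\in W_0$ is a proper closed subset independent of $h$. So the divisor $\{h(x)=0\}\in|H|$ is reduced and has no component in that locus. At the general point of each component, $x^{e_i}$ is a nonzero vector of $W/K$, and it is killed by $h$. Thus the degeneracy divisor contains $\{h(x)=0\}$.
\end{proof}

\begin{lemma}\label{lem:green}
Suppose that $e_i\geq2$ and $(s+1)\rk W<\binom{e_i+1}2$. Put $\omega=2(s+1)\rk W/e_i$. At a general point, for every $A\subset E^\vee$,
$$\dim W'/W'[A]\geq\dim W/W[A]-\omega\dim A,\qquad\dim W_0'[A]\leq\dim W_0[A]+\omega\dim A .$$
\end{lemma}
\begin{proof}
We use Green's hyperplane restriction theorem \cite{G89}. Suppose that a space of forms of degree $e$ has codimension $R$, with Macaulay representation $R=\binom{k_e}{e}+\binom{k_{e-1}}{e-1}+\cdots$, where $k_e>k_{e-1}>\cdots$. Then its restriction to a general hyperplane has codimension at most $\sum_j\binom{k_j-1}{j}$. If $R<\binom{e+2}2$, then $k_j\leq j+1$ for all $j$, and this sum is the number $b$ of indices with $k_j=j+1$. These indices are $e,\dots,e-b+1$, so $b\leq2R/(e+1)$.

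Apply this with $e=e_i-1$ to the annihilator of $(E^\vee\cdot W)\cap E_{e_i-1}$. It shows that the kernel $K_1$ of the contraction on $E^\vee\cdot W$ has dimension at most $\omega$. The preimage of $W'[A]$ in $W$ is $\{w:A\cdot w\subset K_1\}$, which has dimension at most $\dim W[A]+\omega\dim A$. The same holds for $W_0$, and both inequalities follow.
\end{proof}

For lines and planes the kernels have an explicit positivity.

\begin{lemma}\label{lem:kernel}
If $s=1$ and $K\neq0$, then $\rk K=1$ and $\delta(K)=e_iL$. If $s=2$, then $\delta(K)\geq(\rk K-1)L$.
\end{lemma}
\begin{proof}
We have $K\subset\Sym^{e_i}E_h$, where $E_h=\ker(h\colon E\to\cO)$ has rank $s$ and determinant $-L$. This settles the case $s=1$. For $s=2$ and $b=\rk K$, the Wronskian isomorphism
$$\textstyle\bigwedge^b\Sym^{e_i}E_h^\vee\cong\Sym^b(\Sym^{e_i+1-b}E_h^\vee)\otimes\cO\big(\binom b2L\big)$$
gives $\delta(K)\geq\binom b2L\geq(b-1)L$.
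\end{proof}

We call $i$ a \emph{pivot} of a subsheaf of $E_\ee$ if its general fibre contains a vector
$$\xi_i=x^{e_i}+\sum_{j>i}\alpha_jx^{e_j},\qquad\alpha_j\in\bC .$$
The number of pivots is the dimension of the intersection of that fibre with $\bigoplus_i\bC x^{e_i}$.

\begin{lemma}\label{lem:fibre}
Let $W_0'\subset E_\ee$ be obtained by contractions from the sheaf $W_0$ of Proposition \ref{prop:W}, and let $\cA$ be its set of pivots. Suppose that $\gamma$ is not generically finite, and that $Y$ is not covered by rational normal curves of degree at most $s$. Then at a general point there are $u\geq2$ and $A\subset E^\vee$ of dimension $s-u$ such that
$$\dim W_0'[A]\geq(u+1)\sum_{i\in\cA}e_i .$$
\end{lemma}
\begin{proof}
Let $\Gamma\subset Y\cap\Lambda$ be the image of a component of a general fibre of $\gamma|_\tY$. It has positive dimension and is not a rational normal curve. Let $u$ be the dimension of its span, and let $A$ be the space of linear forms on $\Lambda$ vanishing on it. Since $W_0'$ is constant along the fibre, $W_0'[A]$ contains the vectors $\xi_i$, $i\in\cA$, attached to all general points $x\in\Gamma$. The vectors $x^{e_i}$ span a space of dimension $h_\Gamma(e_i)$. Filtering by the first nonzero component gives $\dim W_0'[A]\geq\sum_{i\in\cA}h_\Gamma(e_i)$, and Lemma \ref{lem:rnc}(ii) applies.
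\end{proof}

\subsection{Balanced Schur components}
In the next lemma $E$ is a vector space of dimension $s+1$. Let $\cH$ be a finite direct sum of symmetric powers of $E$, and let $W\subset\cH$ be a subspace of dimension $R$. Take a basis $l_0,\dots,l_s$ of $E^*$ and weights $\sigma_0,\dots,\sigma_s\geq0$, with sum $|\sigma|$. The monomials in the summands of $\cH^*$ acquire weights. Let $\wt_\sigma(W)$ be the largest total weight of a set of monomials restricting to a basis of $W^*$. By the greedy algorithm,
\begin{equation}\label{eq:wt}
\wt_\sigma(W)=\int_0^\infty\dim \mathcal F^u\,du,
\end{equation}
where $\mathcal F^u\subset W^*$ is spanned by the monomials of weight at least $u$.

\begin{lemma}\label{lem:schur}
Suppose that the symmetric powers in $\cH$ have degree at most $D$. Let $p\geq1$, and suppose that $\wt_\sigma(W)\geq p|\sigma|$ for all bases and weights. Then $\bigwedge^RW$ projects nontrivially to an irreducible summand $\bS_\lambda E$ of $\bigwedge^R\cH$, $\lambda=(\lambda_1\geq\dots\geq\lambda_{s+1})$, with
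$$\lambda_{s+1}\geq p-1-\sqrt{2pDs\log(RD+1)} .$$
\end{lemma}
\begin{proof}
Fix a Hermitian metric and an orthonormal basis on $E$, and let $\Omega$ span $\bigwedge^RW$. For a unit vector $v\in E$, let $\mathsf n_v$ denote the Lie algebra action of the orthogonal projector onto $\bC v$.

\emph{Step 1: balancing $\Omega$.} Consider the following function on $\mathrm{GL}(E)$, in which the last term is the Hilbert--Schmidt norm:
$$\psi(g)=\log\|g\Omega\|-(p-1)\log|\det g|+\|g^{-1}\|^2 .$$
By hypothesis, for every unitary $g_2$ and every $\sigma\geq0$, the vector $g_2\Omega$ has a nonzero coordinate of weight at least $p|\sigma|$. By compactness, it has a coordinate of weight at least $(p-\frac12)|\sigma|$ whose modulus is at least a fixed $c_0>0$. Write $g=g_1\operatorname{diag}(e^{\sigma_j})g_2$ with $g_1,g_2$ unitary, and split $\sigma=\sigma^+-\sigma^-$ into positive and negative parts. Applying the above to $\sigma^+$ gives
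$$\psi(g)\geq\log c_0+\tfrac12|\sigma^+|-RD|\sigma^-|+\sum_je^{-2\sigma_j}.$$
So $\psi$ attains a minimum at some $g$. Replace $W$ by $gW$ and $\Omega$ by $g\Omega/\|g\Omega\|$; this does not change which isotypic components vanish. Differentiating $\psi$ at $g$ gives, for every unit vector $v$,
$$\langle\mathsf n_v\Omega,\Omega\rangle=p-1+2\|g^{-1}v\|^2\geq p-1 .$$

\emph{Step 2: an upper bound.} Let $\tau>0$ and $\eta=(1-e^{-\tau D})/D\geq\tau-\tau^2D/2$. The eigenvalues of $\mathsf n_v$ on $\cH$ lie in $[0,D]$, so $e^{-\tau\mathsf n_v}\leq1-\eta\,\mathsf n_v$ there. Let $(w_j)$ be an orthonormal basis of $W$. By Hadamard's inequality,
\begin{equation}\label{eq:upper}
\langle e^{-\tau\mathsf n_v}\Omega,\Omega\rangle=\det\big(\langle e^{-\tau\mathsf n_v}w_j,w_{j'}\rangle\big)\leq\prod_j\big(1-\eta\langle\mathsf n_vw_j,w_j\rangle\big)\leq e^{-\eta(p-1)} .
\end{equation}

\emph{Step 3: averaging.} By Schur's lemma, the average of $e^{-\tau\mathsf n_v}$ over $v$ acts on $\bS_\lambda E$ as the scalar $\chi_\lambda(1,\dots,1,e^{-\tau})/\dim\bS_\lambda E$, where $\chi_\lambda$ is the character. By the branching rule and Weyl's dimension formula, this scalar is at least
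$$e^{-\tau\lambda_{s+1}}\frac{\dim\bS_{(\lambda_1,\dots,\lambda_s)}\bC^s}{\dim\bS_\lambda E}=e^{-\tau\lambda_{s+1}}\prod_{j=1}^s\frac{s+1-j}{\lambda_j-\lambda_{s+1}+s+1-j}\geq\frac{e^{-\tau\lambda_{s+1}}}{(RD+1)^s}.$$
The average of the left side of \eqref{eq:upper} is a convex combination of these scalars, over the $\lambda$ occurring in $\Omega$. So one such $\lambda$ satisfies
$$\lambda_{s+1}\geq p-1-\frac{p\tau D}2-\frac{s\log(RD+1)}\tau .$$
Optimizing in $\tau$ finishes the proof.
\end{proof}

We return to the bundle $E$ on $\tY$. The error in Lemma \ref{lem:schur} is too large for summands of high degree, so we first replace them by copies of $E$.

\begin{proposition}\label{prop:gain}
Let $W\subset E_\ee$ be a subsheaf of rank $R$, where $1\leq e_i\leq d_i$, and let $\cA$ be its set of pivots. Let $p\geq0$, and suppose that
$$\sum_{i\in\cA}e_i\geq p\qquad\text{and}\qquad\dim W/W[A]\geq p\dim A\quad\text{for all }A\subset M/Z .$$
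Then for every $D\geq1$ we have $\delta(W)\geq bL$ for some integer
$$b\geq p-\frac dD-1-\sqrt{2pDs\log\big((R+d)D+1\big)} .$$
\end{proposition}
\begin{proof}
We may assume that $p-d/D\geq1$. Fix a general point $y\in\tY$, with image $x$. The set $J=\{i:d_i>D\}$ is a final segment of $\{1,\dots,c\}$, and $|J|\leq d/D$. For $i\in J$, contraction with a basis of the fixed space $S^{e_i-1}_x$ maps $E_{e_i}$ to a direct sum of copies of $E$. Together with the identity on the other summands, this gives a map of bundles $\Pi\colon E_\ee\to\cH$, where $\cH$ is a sum of symmetric powers of degree at most $D$. At $y$, it kills $\xi_i$ for $i\in\cA\cap J$. Put
$$W_1=\Pi(W_y),\qquad R_1=\dim W_1,\qquad f=\sum_{i\in\cA\cap J}e_i,\qquad W_2=(\bC x)^{\oplus f}\oplus W_1\subset E_y^{\oplus f}\oplus\cH_y .$$
Let $R_2=|\cA\cap J|+R_1$. The map $\Pi$ and the projections to the summands indexed by $\cA\cap J$ induce
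\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^{R_2}W\longrightarrow\bigotimes_{i\in\cA\cap J}E_{e_i}\otimes\bigwedge^{R_1}\cH\ \subset\ E^{\otimes f}\otimes\bigwedge^{R_1}\cH\ \subset\ \bigwedge^{f+R_1}(E^{\oplus f}\oplus\cH).
\end{equation}
At $y$, take the wedge of the $\xi_i$, $i\in\cA\cap J$, with lifts of a basis of $W_1$. Its image under \eqref{eq:wedge} spans $\det W_2$.

We claim that $\wt_\sigma(W_2)\geq(p-|J|)|\sigma|$. Choose $j_0$ with $l_{j_0}(x)\neq0$ and $\sigma_{j_0}$ as large as possible. Let $A_u$ be the space of forms in $\langle l_j:\sigma_j\geq u\rangle$ that vanish at $x$. Then $\int_0^\infty\dim A_u\,du=|\sigma|-\sigma_{j_0}$. The space $\mathcal F^u\subset W_1^*\subset W_y^*$ contains the image of $A_u\cdot\mathcal P$, where
$$\mathcal P=\bigoplus_{i\notin J}S^{e_i-1}\oplus\bigoplus_{i\in J}S_x^{e_i-1}$$
has codimension $|J|$ in $S^{\ee-1}$. This image has dimension at least $(p-|J|)\dim A_u$, and it vanishes on all the $\xi_i$. The space $\mathcal F^u$ also contains the monomials $l_{j_0}^{e_i}$ for $i\in\cA\setminus J$ with $e_i\sigma_{j_0}\geq u$, and these are independent on the span of the $\xi_i$. By \eqref{eq:wt},
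$$\wt_\sigma(W_2)\geq f\sigma_{j_0}+(p-|J|)(|\sigma|-\sigma_{j_0})+\sum_{i\in\cA\setminus J}e_i\sigma_{j_0}\geq(p-|J|)|\sigma| ,$$
as claimed.

Lemma \ref{lem:schur} and \eqref{eq:wedge} now give a nonzero map $\bigwedge^{R_2}W\to\bS_\lambda E$, where $b=\lambda_{s+1}$ satisfies the required inequality. Since $\bS_\lambda E^\vee(-bL)$ is globally generated, $\bigwedge^{R_2}W^\vee(-bL)$ has a nonzero section. Wedging it with general sections of $W^\vee$ gives $\delta(W)\geq bL$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The two alternatives exclude each other, and the bound on the degree in (ii) is Lemma \ref{lem:rnc}(i). So we assume that $Y$ is not covered by rational normal curves. It suffices to show that either $K_\tY\geq H$, or $\gamma$ is generically finite and $K_\tY\geq L$. All implied constants below are absolute.

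\emph{Step 1: the choice of $s$.} By \eqref{eq:first} we may assume that $\kappa\leq t\leq r\leq n$. In particular $d\leq2n+1$. Since $\rho_j\leq r/j$, we have $1\leq\rho_j\leq n^{1/7}$ for $n^{6/7}\leq j\leq\kappa/2$. By the pigeonhole principle, \eqref{eq:run} holds with
\begin{equation}\label{eq:sizes}
s\leq n^{1/7},\qquad n^{6/7}\leq\theta\leq\frac\kappa2,\qquad\theta-q\geq\frac13n^{5/7}\log n .
\end{equation}
Lemma \ref{lem:eps} gives $\epsilon=O(n^{2/7})$. Let $W_0\subset W$ be as in Proposition \ref{prop:W}, so that $\rk W=O(n^{8/7})$.

\emph{Step 2: contractions.} Call an index $i$ \emph{large} if $d_i>n^{5/7}$. As long as there is a large index $i$ such that the current $W_0$ does not contain $x^{e_i}$, we contract at $i$. We stop in any case after $2s+2$ contractions. Let $W_0'\subset W'\subset E_\ee$ be the final pair.

At each step $e_i\geq\frac12n^{5/7}$, while $(s+1)\rk W=O(n^{9/7})$. So Lemma \ref{lem:green} applies with $\omega=O(n^{4/7})$, and these errors add up to $O(n^{5/7})$. We combine this with Proposition \ref{prop:W}(ii) and $\rk W'/W_0'\leq s$. It follows that both $W'$ and $W_0'$ satisfy the second hypothesis of Proposition \ref{prop:gain} for some
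$$p=n+\theta-O(n^{5/7}),\qquad p\leq n+\theta .$$
Likewise Proposition \ref{prop:W}(iii) gives, for all $A\subset E^\vee$,
\begin{equation}\label{eq:small}
\dim W_0'[A]\leq(s+1-\dim A)\,n+O(n^{6/7}).
\end{equation}
Take $D=n^{2/7}$. Whenever Proposition \ref{prop:gain} applies to $W'$ or $W_0'$, it yields, by \eqref{eq:sizes},
\begin{equation}\label{eq:b}
b\geq n+\theta-O\big(n^{5/7}\sqrt{\log n}\big)\geq n+q+\epsilon+2 .
\end{equation}

\emph{Step 3: the case of $2s+2$ contractions.} At most $s$ of them lower $\rk W/W_0$. By Lemma \ref{lem:contract},
$$\delta(W)\geq\delta(W')+(s+2)H .$$
Every index is a pivot of $W'$, and $\sum e_i=d-2s-2\geq p$. So Proposition \ref{prop:gain} applies to $W'$. By \eqref{eq:b} and \eqref{eq:KW}, we get $K_\tY\geq H$.

\emph{Step 4: the case of fewer contractions.} Now every large index belongs to the set $\cA$ of pivots of $W_0'$. Since $W'$ contains every $x^{e_i}$ and $\rk W'/W_0'\leq s$, at most $s$ indices lie outside $\cA$. Therefore
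$$\sum_{i\in\cA}e_i\geq d-sn^{5/7}-2s-2\geq n+\kappa-O(n^{6/7})\geq p .$$
If $\gamma$ were not generically finite, Lemma \ref{lem:fibre} and \eqref{eq:small} would give
$$(u+1)\big(n+\kappa-O(n^{6/7})\big)\leq(u+1)n+O(n^{6/7}),$$
which contradicts $\kappa\geq n^{6/7}\log n-1$. So $\gamma$ is generically finite. Proposition \ref{prop:gain} applies to $W_0'$, and $\delta(W_0)\geq\delta(W_0')$. By \eqref{eq:b} and \eqref{eq:KW0}, we get $K_\tY\geq L$.
\end{proof}

Corollary \ref{cor:hierarchy} follows, because its hypothesis says that $r-2<(e+1)\kappa$.

\section{Proof of Theorems \ref{thm:conics} and \ref{thm:lines} and Corollary \ref{cor:sharp}}\label{s:explicit}

For $s\leq2$ we do not need Proposition \ref{prop:gain}. We contract until all the $e_i$ vanish, and use Lemma \ref{lem:kernel}. This \emph{complete contraction} has $d$ steps and ends inside $\cO^{\oplus c}$. Let $\ell$ be the number of indices $j$ with $\rho_j=1$. If $\ell\geq2$, then \eqref{eq:run} holds with $s=1$, $\theta=r'=t$ and $q=t-\ell\leq t-2$. Lemma \ref{lem:eps} then reads
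\begin{equation}\label{eq:eps1}
(t-1)\epsilon\leq r-t .
\end{equation}

\begin{lemma}\label{lem:lines}
Suppose that $\ell\geq2$, and that $\epsilon=0$ or $t\geq4$. Then $Y$ is covered by lines, or its canonical map is generically finite.
\end{lemma}
\begin{proof}
If $\gamma$ is not generically finite, then $Y$ is covered by lines. Otherwise we contract $W_0$ completely. At least $\rk W_0-c\geq n-2+t-\epsilon$ steps have a nonzero kernel, and at most $c$ of these have $e_i=1$. Hence $\delta(W_0)\geq(2(n-2+t-\epsilon)-c)L$, and \eqref{eq:KW0} gives
$$K_\tY\geq(n-c-5+2t-q-3\epsilon)L .$$
By \eqref{eq:eps1}, $n-c\geq r+1\geq t+1+(t-1)\epsilon$. So the coefficient is at least $2t-2+(t-4)\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conics}]
Put $a=0$ for the first assertion and $a=1$ for the second. The hypothesis is $r\leq3\kappa-6-5a$. By \eqref{eq:first} we may assume that $t\geq\kappa-a+1$. Then $t\leq r\leq3t-9$, so $t\geq5$, and Lemma \ref{lem:lines} settles the case $\ell\geq2$.

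Suppose that $\ell\leq1$. Let $\theta=t-\ell\geq\kappa-a$, and let $q$ be the number of indices with $\rho_j\geq3$. Since $2t-\ell\geq2\kappa-2a+1$, we have
$$q\leq r-(2t-\ell)\leq\kappa-7-3a\leq\theta-7 .$$
So \eqref{eq:run} holds with $s=2$ and $r'=2t-\ell$, and
\begin{equation}\label{eq:room}
r'-q\geq\kappa+8+a .
\end{equation}
Lemma \ref{lem:eps} gives $(\theta-2)\lceil\epsilon/2\rceil\leq r-r'\leq\theta-7$, so $\epsilon=0$. By Lemma \ref{lem:kernel}, the kernels in any complete contraction of $W$ contribute to $\delta(W)$ at least
$$(\rk W-c-d)L=(n+r'-\kappa-5)L .$$
For $W_0$ the same holds with the coefficient lowered by $2$. If $\gamma$ is generically finite, \eqref{eq:KW0} and \eqref{eq:room} give $K_\tY\geq aL$, and we are done.

Suppose that $\gamma$ is not generically finite. We contract at indices with $e_i\geq1$ and $x^{e_i}\notin W_0$ for as long as possible. If this stops after at most five steps, every index with $e_i\geq1$ is a pivot of the final sheaf $W_0'$. Lemma \ref{lem:fibre} and Proposition \ref{prop:W}(iii) then give $3(d-5)\leq\rk W_0\leq3(n-2)$. This is false, since $\kappa\geq q+7$. So there are at least six such steps, and by Lemma \ref{lem:contract} at least four of them gain $H$. Completing the contraction, we find $\delta(W)\geq4H+(n+r'-\kappa-5)L$. Now \eqref{eq:KW} and \eqref{eq:room} give $K_\tY\geq H$.
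\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
The hypothesis is $r\leq2(\kappa-a)$, and \eqref{eq:first} gives $t\geq\kappa-a+1$. Thus $2t-\ell\leq r\leq2t-2$. So $\ell\geq2$, and $\epsilon=0$ by \eqref{eq:eps1}. For $a=0$ we conclude by Lemma \ref{lem:lines}.

Let $a=1$. Then $\kappa\geq2$, because $r\geq2$. Suppose that the general line $\Lambda$ is not contained in $X$. Some $F_i|_\Lambda$ is then a nonzero section of $\Sym^{d_i}E^\vee$ vanishing at $x$, that is, a section of $\cO(L-H)\otimes\Sym^{d_i-1}E^\vee$. Restricting it to $E_h\cong\cO(-L)$ for general $h$ shows that $d_cL\geq H$.

The corank of $W$ in $E_\dd$ is $\beta=\kappa+2-t\leq2$. So exactly $\beta$ steps of a complete contraction of $W$ have zero kernel. Each of them gains $H$, by Lemma \ref{lem:contract} applied to the pair $0\subset W$. By Lemma \ref{lem:kernel},
$$\delta(W)\geq\beta H+\Big(\sum_i\binom{d_i+1}2-\beta d_c\Big)L .$$
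As $n+q\leq n+t-2=d-1-\beta$, inequality \eqref{eq:KW} gives
$$K_\tY\geq(\beta-2)H+\Big(\sum_i\binom{d_i}2+1+\beta-\beta d_c\Big)L .$$
We have $\sum_i\binom{d_i}2\geq d-c+\binom{d_c-1}2$ and $\binom{d_c-1}2\geq3d_c-9$. Moreover $d-c\geq t+\kappa+2\geq8-\beta$. So the coefficient of $L$ is at least $(3-\beta)d_c$. Hence $K_\tY\geq H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
(i) We have $\kappa\geq r-1$ and $r\geq2+2a$, so \eqref{eq:linear} holds. By Lemma \ref{lem:rnc}(i), the union of the lines has dimension less than $k$. Now apply Theorem \ref{thm:lines}.

(ii) The inequality says that $r\leq2\kappa+1$. If it holds, then $r\leq3\kappa-6$, because $\kappa\geq7$. So Theorem \ref{thm:conics} applies, and Lemma \ref{lem:rnc}(i) excludes conics.

Conversely, let $r\geq2\kappa+2$, and put $m=n-c$. Take a smooth conic $C\cong\bP^1$, with normal bundle $\cK_0=\cO(4)\oplus\cO(2)^{n-2}$ in $\bP^n$. Take general $F_i$ vanishing on $C$, and set $\cK_i=\ker(dF_i\colon\cK_{i-1}\to\cO(2d_i))$. Every map $\cK_{i-1}\to\cO(2d_i)$ extends to $\cK_0$, as the $d_i$ are non-decreasing. It comes from an equation, as $C$ is cut out by a quadric and hyperplanes. So $dF_i$ is a general map, and it is surjective.

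We claim that $\cK_i$ is balanced for $i\geq1$. We have $\Ext^1(\cK_i,\cK_{i-1})=0$: for $i=1$ because $\cK_1$ does not contain $\cO(4)$, and for $i>1$ by induction. Hence the Kodaira--Spencer map
$$\Hom(\cK_{i-1},\cO(2d_i))\longrightarrow\Hom(\cK_i,\cO(2d_i))\longrightarrow\Ext^1(\cK_i,\cK_i)$$
is surjective, and the general kernel is balanced. Thus $\cK_c=\cO^{m-3-2\kappa}\oplus\cO(-1)^{2\kappa+2}$. It follows that a general $X$ contains a family of conics of dimension $m-3-2\kappa\geq k-1$, with generically finite evaluation map.

The union of a conic and a line meeting it outside its plane depends on $4n-1$ parameters and imposes $3d+c$ conditions. For a coplanar line these numbers are $3n+1$ and $3d$. So the conics of $X$ meeting a line of $X$ form a family of dimension at most $m-4-3\kappa$, and a general member of our family meets no line. A general subfamily of dimension $k-1$ sweeps out a $k$-dimensional subvariety of geometric genus zero which is not contained in the union of the lines.
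\end{proof}

\begin{thebibliography}{Abe23}
\bibitem[Abe23]{Abe23} T. Abe, \emph{Subvarieties of geometric genus zero of a very general hypersurface}, Algebr. Geom. 10 (2023), 41--86.
\bibitem[BP26]{BP26} F. Bastianelli and G. Pacienza, \emph{Subvarieties of complete intersections of large degree}, arXiv:2602.13083.
\bibitem[C03]{C03} H. Clemens, \emph{Lower bounds on genera of subvarieties of generic hypersurfaces}, Comm. Algebra 31 (2003), 3673--3711.
\bibitem[CR04]{CR04} H. Clemens and Z. Ran, \emph{Twisted genus bounds for subvarieties of generic hypersurfaces}, Amer. J. Math. 126 (2004), 89--120; see also arXiv:math/0204256.
\bibitem[E88]{E88} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988), 163--169.
\bibitem[FW20]{FW20} C. Franks and M. Walter, \emph{Minimal length in an orbit closure as a semiclassical limit}, arXiv:2004.14872.
\bibitem[G89]{G89} M. Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389, Springer, 1989, 76--86.
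\bibitem[KN79]{KN79} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.
\bibitem[KW01]{KW01} M. Keyl and R. F. Werner, \emph{Estimating the spectrum of a density operator}, Phys. Rev. A 64 (2001), 052311.
\bibitem[LZ26]{LZ26} S. Lou and J. Zhao, \emph{Algebraic hyperbolicity of very general hypersurfaces in projective spaces}, arXiv:2609.15628.
\bibitem[N84]{N84} L. Ness, \emph{A stratification of the null cone via the moment map}, with an appendix by D. Mumford, Amer. J. Math. 106 (1984), 1281--1329.
\bibitem[P03]{P03} G. Pacienza, \emph{Rational curves on general projective hypersurfaces}, J. Algebraic Geom. 12 (2003), 245--267.
\bibitem[P04]{P04} G. Pacienza, \emph{Subvarieties of general type on a general projective hypersurface}, Trans. Amer. Math. Soc. 356 (2004), 2649--2661.
\bibitem[RY20]{RY20} E. Riedl and D. Yang, \emph{Rational curves on general type hypersurfaces}, J. Differential Geom. 116 (2020), 393--403.
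\bibitem[S26]{S26} H. Seo, \emph{Genus bounds for curves in complete intersections}, arXiv:2612.33217.
\bibitem[V96]{V96} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213.
\bibitem[V98]{V98} C. Voisin, \emph{A correction: ``On a conjecture of Clemens on rational curves on hypersurfaces''}, J. Differential Geom. 49 (1998), 601--611.
\end{thebibliography}

\end{document}
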